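\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\mathrm e}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\sm}{\mathsf m}
\newcommand{\sq}{\mathsf q}
\newcommand{\sd}{\mathsf d}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Local Equilibrium and Fourier's Law\\ in the Stationary State of an Interacting Bose Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
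\maketitle

\begin{abstract}
We consider a strip of $N$ wires, each carrying a massless chiral Bose field, placed between two reservoirs. Neighbouring wires are coupled linearly, and every wire contains a periodic array of sine-Gordon junctions. The Hamiltonian is local, periodic and independent of time, and none of its couplings is scaled with $N$. We show that the system converges to a non-equilibrium stationary state (NESS), and that this state obeys Fourier's law with a finite conductivity. Furthermore, the NESS is in local thermal equilibrium. As $N\to\infty$, its restriction to a fixed number of adjacent wires approaches in norm, at all but $o(N)$ positions, the thermal state at the temperature predicted by Fourier's law. The results hold for all reservoir temperatures. They also hold for reservoirs with non-thermal spectra, whose radiation the strip converts into black-body radiation.
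\end{abstract}

\section{Introduction}

This paper concerns the structure of non-equilibrium stationary states (NESS) of extended quantum systems. Thermodynamics makes two predictions about a large body placed between two reservoirs. Every small part of the body should be in thermal equilibrium, at a slowly varying temperature (local equilibrium), and the heat current should be proportional to the gradient of that temperature (Fourier's law). Their derivation from Hamiltonian dynamics is an old problem, see \cite{BLR} and the recent review \cite{GLM}.

For a system with finitely many levels, weakly coupled to free reservoirs, existence and stability of the NESS are well understood \cite{JP,MMS,DK}. Merkli, M\"uck and Sigal \cite{MMS} stress that these states lack an intrinsic description comparable to the KMS condition, and they count the finite dimension among the main limitations of the theory. For a large system, local equilibrium is the expected description. However, the standard solvable Hamiltonian models, such as harmonic crystals \cite{RLL} and homogeneous conformal field theories \cite{BD}, transport heat ballistically. Fourier's law, in some cases with local equilibrium, is known when the bulk dynamics is stochastic \cite{KMP,BO,GKR} or when a reservoir is attached to every site \cite{BLL}. Results for deterministic systems rely on limits in which the interaction becomes rare or weak \cite{LS,DL,DHM}, or on a fast external chaotic force \cite{CLO}. For the related problem of approach to equilibrium in closed quantum systems see \cite{JPS}.

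Here we prove both predictions for a two-dimensional network of interacting Bose fields. The whole system, reservoirs included, evolves under a time-independent local Hamiltonian. The bulk has no noise, disorder or thermostats, and we take the limit $t\to\infty$ before $N\to\infty$, at fixed couplings. The local Planck distribution is produced by the bulk dynamics, and it appears even when the reservoirs are not thermal. We know of no published result of this kind.

The model combines two elements. The first is a directed network of beam splitters, of the type used for the surface of a layered quantum Hall system \cite{CD,BF}. The second is the sine-Gordon junction which acts as an $SU(2)$ rotation \cite{CKLM} (see also \cite{KFP}). Each element is solvable by itself, but they are linear in different variables. Our starting point is that a junction acts on the outgoing field as an energy-conserving quantum channel. This lets us adapt two tools from stochastic models, duality for low moments \cite{KMP,GKR} and the entropy production method \cite{GPV,FFL}. We then identify the local states by a rigidity theorem for Liouville's equation. (The same equation determines the thermal two-point function of the large-$q$ SYK model \cite{MS}.)

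Our results have the following limitations:
\begin{itemize}
\item[(i)] The fields are chiral, and we use that no signal returns to a junction it has passed. Heat is conducted across the strip while the field drifts along it. A one-dimensional chain is not covered.
\item[(ii)] The integrated strength of the junctions has one particular value, and the linear coupling is restricted to an interval.
\item[(iii)] Local equilibrium is obtained at all but $o(N)$ positions, and without a rate.
\end{itemize}

The model, an outline of the proofs and the plan of the paper are in Section \ref{s2}.

\section{Model and Approach}\label{s2}

A single wire carries a Bose field moving to the right with unit speed. It is described by the current $J(u)$, $u\in\R$, a free field on the Fock space $\cH_0$ with vacuum state
\begin{equation}
\omega_0(J(u)J(v))=-(u-v+i0)^{-2}=\int_0^\infty k\,\e^{ik(u-v)}dk .
\end{equation}
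For a bounded interval $I$, let $\cA(I)$ be the von Neumann algebra generated by the $W(f)=\e^{iJ(f)}$, $f\in C_c^\infty(I)$, and let $\cA^\ell(I)$ be its $\ell$-th tensor power. Colons denote Wick ordering with respect to $\omega_0$. The energy density, which equals the energy flux, is $\Theta/4\pi$ with $\Theta=\wick{J^2}$.

We also regard $\R$ as a punctured circle with angle $\vartheta=2\arctan u$. The modes $a_j=\frac1{2\pi}J(\e^{-ij\vartheta})$, $j\ge1$, satisfy $[a_j,a_j^*]=j$, and $L_0=\sum_j a_j^*a_j$ has compact resolvent.

We call a locally normal state $\rho$ \emph{homogeneous} if it is invariant under translations of $u$. If it has a two-point function, then
\begin{equation}
\rho(\wick{J(u)J(v)})=\int \e^{ik(u-v)}\mu(dk)
\end{equation}
with an even measure $\mu$, the \emph{spectrum} of $\rho$. This measure is positive, because on $k\le0$ it is the Fourier transform of the full two-point function. The thermal state $\omega_T$ is the centred Gaussian state with the Planck spectrum $|k|(\e^{|k|/T}-1)^{-1}dk$, whose total mass is $\pi^2T^2/3$.

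The junctions are built from the fields $J^c=\sqrt2\,\wick{\cos\sqrt2\phi}$ and $J^s=\sqrt2\,\wick{\sin\sqrt2\phi}$, where $\phi'=J$. We use the following standard facts about the $SU(2)$ current algebra at level one \cite{FK,PS,BMT,BS} (for (F2) see also \cite{BK}).
\begin{itemize}
\item[(F1)] The currents $J,J^c,J^s$ act on $\cH=\bigoplus_{m\in\Z}\cH_m$ and generate algebras $\cF(I)$, which commute for disjoint intervals. The group $SO(3)$ rotates the three currents. It acts by unitaries which preserve the vacuum $\Omega$, the operator $L_0$, the field $\Theta$ and every $\cF(I)$. The rotations about the $J$-axis have fixed space $\cH_0$ and fixed algebra $\cA(I)$. We write $E:\cF(I)\to\cA(I)$ for the average over them. On $\cH_m\cong\cH_0$, the field $J$ is the vacuum current plus $m$ times a fixed smooth function, and $L_0$ is shifted by $m^2$.
\item[(F2)] If $b\in C_c^\infty(I)$ and $\int b=1$, then $\cF(I)$ is the crossed product of $\cA(I)$ by the automorphism $J\mapsto J+2\pi\sqrt2\,b$. Rotation about the $J$-axis by an angle $\theta$ multiplies the implementing unitary $F$ by $\e^{i\theta}$. Translations multiply $F$ by a phase and a Weyl operator.
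\item[(F3)] The automorphism $\Ad\e^{iJ^c(f)}$ preserves every $\cF(I)$. If $f$ equals a constant $c$ on $I$, it acts on $\cF(I)$ as the rotation by $2\pi\sqrt2\,c$ about the $J^c$-axis.
\item[(F4)] The smeared currents are bounded relative to $L_0^{1/2}$, and
\begin{equation}\label{vertex}
E\big(J^s(u)J^s(v)\big)=-(u-v+i0)^{-2}\ \wick{\cos\Big(\sqrt2\int_v^uJ\Big)} .
\end{equation}
\end{itemize}

The \emph{strip} consists of $N$ parallel wires $y=1,\dots,N$, with coordinate $x\in\R$. For every $n\in\Z$ and every $y\in\{0,\dots,N\}$ with $y\equiv n$ (mod 2), a splitter at $x=n$ joins $y$ and $y+1$:
\begin{equation}\label{split}
\begin{pmatrix}J_y\\J_{y+1}\end{pmatrix}(n+0)=
\begin{pmatrix}\sqrt{1-p}&\sqrt p\\-\sqrt p&\sqrt{1-p}\end{pmatrix}
\begin{pmatrix}J_y\\J_{y+1}\end{pmatrix}(n-0).
\end{equation}
Here the labels $0$ and $N+1$ stand for a \emph{lead}, a separate copy of the line which touches the strip only at the contact point $x=n$. The leads labelled $0$ form the left reservoir, and the others form the right reservoir.

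The piece $(n,n+1)$ of wire $y$ is the \emph{link} $e=(n,y)$, and the links with a given $n$ form \emph{layer} $n$. Each link has its own field $\phi_e$, a primitive of the current with an independent angular zero mode. The Hamiltonian is
\begin{equation}\label{ham}
H=\frac1{4\pi}\sum_{\text{wires, leads}}\int\wick{J(x)^2}\,dx+\sum_{e=(n,y)}\int\lambda(x-n)\,J_e^c(x)\,dx ,
\end{equation}
with a real $\lambda\in C_c^\infty((\frac12,\frac34))$. The terms of the second sum are the \emph{junctions}.

To make this precise, we solve \eqref{split} in terms of a family $\tilde J$ of independent free currents, one for each wire and each lead. In layer $0$ the physical currents are the components of $\tilde J$. In other layers they are obtained from $\tilde J$ by the intervening rotations \eqref{split}. Thus link $e$ carries the current $J_e=\langle v_e,\tilde J\rangle$, where $v_e$ is a finitely supported unit vector, and this formula defines $J_e$ on the whole line. We call such linear combinations \emph{components}. The components of the links in one layer and those of the leads in that layer form an orthonormal basis.

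Fix $b\in C_c^\infty((\frac14,\frac12))$ with $\int b=1$. A \emph{local algebra} is the von Neumann algebra of finitely many components on a bounded interval, crossed with finitely many of the commuting automorphisms $\tilde J\mapsto\tilde J+2\pi\sqrt2\,b(\cdot-n)v_e$. The implementing unitaries $F_e$ commute with each other and represent the zero modes. The algebra of observables $\cO$ is the $C^*$-inductive limit of the local algebras. By (F2), $J_e$ and $F_e$ generate a copy $\cF_e$ of the net $\cF$, and this defines $J^c_e$. \emph{Gauge transformations} multiply the $F_e$ by independent phases.

An observable is \emph{localized} in $X\subset\R$ if it is built from currents supported in $X$ and from algebras $\cF_e(I)$ with $I$ contained in $X$ and in the link $e$. We write $\cO_{<x}$ for the local observables localized in $(-\infty,x)$. We write $\cO^{\ge n}$ for the local observables which contain no $F_e$ from a layer below $n$.

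For $S\subset\Z$, let $\tau_S^t$ be the dynamics of \eqref{ham} in which only the junctions of the layers in $S$ are kept. We set $\tau_0=\tau_\emptyset$, $\tau_{<n}=\tau_{(-\infty,n)}$ and $\tau=\tau_\Z$. These groups are constructed in Appendix \ref{appA}, where we prove the following. Let $R$ be the rotation of (F3) with $c=\int\lambda$.

\begin{proposition}\label{dyn}
The $\tau_S^t$ are groups of automorphisms of $\cO$, normal on local algebras, which commute with the gauge transformations of the layers outside $S$.
\begin{itemize}
\item[(a)] For $t\ge0$, $\tau^t_S$ maps $\cO_{<n+1/2}$ into itself, and there it does not depend on the junctions in layers $\ge n$. Moreover, $\tau_S^{1/2}$ maps $\cO_{<n+1}$ into $\cO_{<n+1/2}$.
\item[(b)] If $S\subset(-\infty,n)$ and $t\ge0$, then $\tau_S^t\tau_0^{-t}$ acts on each local algebra as conjugation by a unitary in $\cO_{<n}$, built from the $\cF_e$ of the layers in $S$.
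\item[(c)] On $\cO^{\ge n}$ the M{\o}ller limit $\Xi_n=\lim_{s\to\infty}\tau^s_{<n}\tau_0^{-s}$ is attained at finite $s$. It fixes the observables localized in $(n,\infty)$, and $\tau^t_{<n'}\,\Xi_n=\Xi_n\,\tau^t_{[n,n')}$ for $n'\ge n$.
\item[(d)] If $A\in\cO_{<n}$ contains only currents, then $\Xi_{n+1}(A)=\Xi_n(R_nA)$, where $R_n$ applies $R$ in each $\cF_e$ of layer $n$.
\end{itemize}
\end{proposition}

For a state $\psi$ on $\cO$, let $\psi_n$ be the restriction of $\psi\circ\Xi_n$ to the algebras $\cA^N(I)$, $I\subset(-\infty,n)$, of the currents $J_{n,1},\dots,J_{n,N}$. By (a) and (c),
\[
\Xi_n(J_{n,y}(x-t))=\tau^t(J_{n,y}(x)),\qquad n<x<n+\tfrac12,\quad t\ge0 .
\]
Hence $\psi_n$ describes the entire time history of the fields entering layer $n$. If $\psi$ is stationary, then $\psi_n$ extends to a homogeneous state on the line, which agrees with $\psi$ on $(n,n+\frac12)$.

We outline the proofs. In Section \ref{s4} we show that $\psi_{n+1}$ is the image of $\psi_n$ under an explicit quantum channel. In Section \ref{s5} we prove that the iterates of this channel converge, which yields the NESS. In Section \ref{s6} we find closed equations for the energy and for three moments of the next order. They give Fourier's law, and they show that the second moment of the local spectrum is asymptotically no larger than its thermal value. In Section \ref{s7} we bound the entropy production of the whole strip uniformly in $N$. This forces typical local limits of the NESS to be invariant under the junctions and under all rotations of the wires. In Section \ref{s8} we show that these symmetries, together with the bound on the second moment, characterize the thermal state. The appendices contain the construction of the dynamics and two technical lemmas.

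\section{Assumptions and Results}

\begin{itemize}
\item[(A)] \emph{Couplings.} We have $0<p\le\frac15$ and $\int\lambda=\frac1{4\sqrt2}$. Thus $R$ is a rotation by $\pi/2$, and $R(J)=\pm J^s$.
\item[(B)] \emph{Reservoirs.} The reservoir states $\omega_L,\omega_R$ are centred, homogeneous and Gaussian, and their spectra $\mu_L,\mu_R$ have finite moments of all orders. We denote the total masses by $\ve_L,\ve_R$, and we define $T_L,T_R\ge0$ by $\ve_{L,R}=\pi^2T_{L,R}^2/3$.
\item[(C)] \emph{Initial state.} The state $\psi$ is locally normal, gauge invariant, and invariant under the lattice translation $x\mapsto x+2$. For every $n$, in the restriction of $\psi$ to $\cO_{<n}$, the leads with contact points greater than $n$ are independent of each other and of everything else, and each is in the state of its reservoir.
\end{itemize}

{\it Remarks.} 1) The thermal states at any two temperatures $T_L,T_R$ satisfy (B). So do many non-thermal states, for instance monochromatic ones.

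2) The state $\omega_L$ is the average of the coherent states $\omega_\zeta=\omega_0\circ(J\mapsto J+\zeta)$ over a centred stationary Gaussian process $\zeta$ with smooth paths and spectral measure $\mu_L$. The same holds for $\omega_R$. To get an example for (C), start from the vacuum, displace each lead by an independent copy of $\zeta$, cut off smoothly within unit distance before the contact point, and extend to $\cO$ by gauge invariance. In this example the strip is initially in its vacuum.

\medskip
Set $\nu=p/(1-p)$, and define the profile and the conductivity
\begin{equation}
T(\xi)=\big[(1-\xi)T_L^2+\xi T_R^2\big]^{1/2},\quad 0\le\xi\le1,\qquad\qquad \kappa(T)=\frac{\pi\nu}{12}\,T .
\end{equation}
Our main results are the following three theorems.

\begin{theorem}\label{T1}
Assume (A) and (B). For every $N$ there is a locally normal $\tau$-invariant state $\eta_N$ such that
\[
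\lim_{t\to\infty}\psi(\tau^t(A))=\eta_N(A)
\]
for all $A\in\cO$ and all $\psi$ satisfying (C).
\end{theorem}

We write $\eta_{N,n}$ for the homogeneous state $(\eta_N)_n$, and $\mu_{n,y}$ for its spectrum on wire $y$. The mean energy flux entering the link $(n,y)$ is $\mu_{n,y}(\R)/4\pi$. Junctions conserve this flux, and two adjacent wires meet once in every two units of length. The heat current from $y$ to $y+1$, per unit length, is therefore
\[
j_y=\frac1{8\pi}\big(\mu_{n,y+1}(\R)-\mu_{n-1,y+1}(\R)\big),\qquad n\equiv y,\quad 0\le y<N .
\]

\begin{theorem}[Fourier's law]\label{T2}
Assume (A) and (B). Then $\mu_{n,y}(\R)=\frac{\pi^2}3T(y/N)^2+O(1/N)$ uniformly in $n$ and $y$, and
\begin{equation}\label{current}
j_y=\frac{\pi\nu}{24}\,\frac{T_L^2-T_R^2}{N+1+\nu}.
\end{equation}
In particular, $Nj_y\to-\kappa(T(\xi))\,T'(\xi)$ for $0<\xi<1$.
\end{theorem}

\begin{theorem}[Local equilibrium]\label{T3}
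Assume (A) and (B). Fix $n$, $\ell\ge1$ and a bounded interval $I$. Let $\eta_{N,n}^{(y)}$ be the restriction of $\eta_{N,n}$ to the algebra $\cA^\ell(I)$ of the wires $y,\dots,y+\ell-1$. Then
\begin{equation}\label{lte}
\lim_{N\to\infty}\frac1N\sum_{y=1}^{N-\ell+1}\big\|\eta^{(y)}_{N,n}-\omega_{T(y/N)}^{\otimes\ell}\big\|=0 .
\end{equation}
\end{theorem}

{\it Remarks.} 3) The norm in \eqref{lte} controls all bounded observables of the $\ell$ wires over a time window of arbitrary fixed length. Thus $T(\xi)$ is a temperature in the full thermodynamic sense.

4) The limit in \eqref{lte} depends on the reservoirs only through their energy fluxes. If these are equal, the bulk reaches equilibrium at the temperature fixed by conservation of energy, whatever $\mu_L$ and $\mu_R$ are.

5) The nonlinearity is essential. For $\lambda=0$, every local spectrum is a convex combination of $\mu_L$ and $\mu_R$, and a proper combination of two different Planck spectra is not a Planck spectrum.

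6) For thermal reservoirs with $T_L\neq T_R$, both positive, the entropy production per unit length $j_y(T_R^{-1}-T_L^{-1})$ is strictly positive and of order $1/N$.

\section{Evolution across one layer}\label{s4}

From now on we assume (A) and (B). Let $\cE=E\circ R$, restricted to $\cA(I)$. It is a normal, unital, completely positive map of $\cA(I)$ into itself. For a normal state $\rho$ on $\cA^N(I)$ we define $\cP_n\rho$ in four steps:
\begin{enumerate}
\item Compose $\rho$ with $\cE$ on every wire.
\item Take the product with $\omega_L$, $\omega_R$ for the leads with contact point $n$.
\item Apply the rotations \eqref{split} located at $x=n$.
\item Restrict to the $N$ wires.
\end{enumerate}
The map $\cP_n$ is a contraction and depends only on the parity of $n$. It commutes with translations of $u$ and with restriction to subintervals.

\begin{proposition}\label{rec}
If $\psi$ satisfies (C), then $\psi_{n+1}=\cP_{n+1}\psi_n$ on $\cA^N(I)$ for all $I\subset(-\infty,n)$.
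\end{proposition}

{\it Proof.} By \eqref{split}, an observable $A$ of the currents of layer $n+1$ is an observable of the currents of layer $n$ and of the incoming leads with contact point $n+1$. By Proposition \ref{dyn}(d), $\psi(\Xi_{n+1}A)=\psi(\Xi_nR_nA)$. The map $\Xi_n$ commutes with the gauge transformations of layer $n$, and $\psi$ is invariant under them. Hence we may replace $R$ by $E\circ R$ on every wire. By Proposition \ref{dyn}(b), $\Xi_n$ fixes the leads in question, and it maps the currents of layer $n$ to observables in $\cO_{<n}$ which do not involve these leads. The claim now follows from (C). \qed

We call a state \emph{smooth} if, on every bounded interval, it is given by a density matrix on $\cH_0^{\otimes\ell}$ for which the total $L_0$ has finite moments of all orders. In a smooth state, Wick monomials in $J$ and its derivatives have expectations which are smooth functions of the positions. Smooth states are norm dense in the normal states of $\cA^\ell(I)$.

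The states $\omega_L$ and $\omega_R$ are smooth by Remark 2, since on $I$ the state $\omega_\zeta$ is the vector state of $W(f)\Omega$, with $f$ proportional to a cut-off primitive of $\zeta$. The maps $\cP_n$ preserve smoothness. Indeed, $R$ and the splitters commute with $L_0$, and by (F1) the sector $\cH_m$ is represented on $I$ in $\cH_0$ by a displacement $W(mf)$ with a fixed test function $f$.

\begin{lemma}\label{wick}
In smooth states we have $\cE(J)=\cE(J')=0$ and $\cE(\Theta)=\Theta$. Modulo multiples of $\Theta''$,
\begin{equation}\label{deg4}
\cE(\wick{J'^2})=\tfrac16\wick{J'^2}+\tfrac13\wick{J^4},\qquad
\cE(\wick{J^4})=\tfrac53\wick{J'^2}+\tfrac13\wick{J^4}.
\end{equation}
These identities may be multiplied by Wick monomials of other wires.
\end{lemma}

{\it Proof.} The first assertions follow from $E(J^s)=0$ and (F1). Let $u=x+\frac r2$ and $v=x-\frac r2$. By \eqref{vertex},
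\[
\cE(\wick{J(u)J(v)})=\frac{1-\wick{\cos(\sqrt2\int_v^uJ)}}{r^2}
=\Theta(x)+r^2\big(\tfrac1{12}\wick{JJ''}-\tfrac16\wick{J^4}\big)(x)+O(r^4).
\]
On the other hand, $\wick{J(u)J(v)}=\Theta(x)+\frac{r^2}4(\wick{JJ''}-\wick{J'^2})(x)+O(r^4)$, and $\wick{JJ''}=-\wick{J'^2}$ modulo $\Theta''$. Comparing coefficients gives the first identity in \eqref{deg4}. By Wick's theorem,
\begin{equation}\label{TT}
\Theta(u)\Theta(v)=2(r+i0)^{-4}-4(r+i0)^{-2}\wick{J(u)J(v)}+\wick{J(u)^2J(v)^2}.
\end{equation}
The coefficient of $r^0$ is $\wick{J^4}+2\wick{J'^2}$ modulo $\Theta''$. It is $SO(3)$-invariant, and this gives the second identity. \qed

Let $y^*$ be the partner of $y$ in the splitters at $x=n$. After step 1, every Wick monomial containing some wire or lead exactly once has expectation zero. Hence for smooth $\rho$,
\begin{equation}\label{energy}
(\cP_n\rho)(\Theta_y(u))=(1-p)\,\rho(\Theta_y(u))+p\,\rho(\Theta_{y^*}(u)),
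\end{equation}
where $\rho(\Theta_0)$ is to be read as $\ve_L$ and $\rho(\Theta_{N+1})$ as $\ve_R$.

The next lemma, proved in Appendix \ref{appB}, converts bounds on these moments into compactness.

\begin{lemma}\label{bounds}
(a) For every bounded interval $I$ there are $h\in C_c^\infty(\R)$, a constant $C$, and a linear map $\iota:C^\infty(S^1)/\R\to C_c^\infty(\operatorname{supp}h)$ which preserves the commutation relations and is the identity on $C_c^\infty(I)$, with the following property. If $\rho$ is a smooth state of $\ell$ currents, its pull-back by $\iota$ is given by a density matrix $\varrho$ on $\cH_0^{\otimes\ell}$ with
\[
\Tr\varrho L_0\le C\sum_y\big(1+|\rho(\Theta_y(h^2))|\big).
\]

(b) For real $f\in C_c^\infty(\R)$ and every smooth homogeneous $\rho$,
\[
\rho(J(f)^4)\le C_f\big(1+\rho(\Theta)+\rho(\wick{J^4}+2\wick{J'^2})\big).
\]
\end{lemma}

Since $L_0$ has compact resolvent, (a) shows that smooth states with locally bounded energy density form a relatively norm compact set on $\cA^\ell(I)$. By lower semicontinuity, the bound on $\Tr\varrho L_0$ passes to their local limits.

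\section{Proof of Theorem \ref{T1}}\label{s5}

\begin{proposition}\label{conv}
The map $\cP=\cP_n\cP_{n-1}$ has a unique fixed normal state $\eta_{N,n}$ on $\cA^N(I)$, and $\cP^j\rho\to\eta_{N,n}$ in norm for every normal state $\rho$.
\end{proposition}

By uniqueness, the fixed states for different $I$ are consistent and define a homogeneous state on the line. We prove the proposition after deducing the theorem.

\medskip
{\it Proof of Theorem \ref{T1}.} It suffices to consider a local observable $A$. Choose $n<n'$ such that $A$ is localized in $(n,n')$ and involves only the components of layer $n$ and of the incoming leads with contact points greater than $n$. By Proposition \ref{dyn}(a),(c), for $t\ge0$,
\[
\psi(\tau^tA)=\psi'(\tau^t_{[n,n')}A),\qquad\psi'=\psi\circ\Xi_n .
\]
The state $\psi'$ is invariant under the gauge transformations of the layers $m\ge n$. Let $E_m$ be the average over those of layer $m$. For $B\in\cO^{\ge n}\cap\cO_{<m+1}$, Proposition \ref{dyn}(a),(b) gives
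\[
\psi'(\tau^{t+1}_{[n,m+1)}B)=\psi'(\tau^t_{[n,m)}B'),\qquad
B'=\tau^{1/2}_{[n,m)}E_m\tau^{1/2}_{[n,m+1)}B\ \in\ \cO^{\ge n}\cap\cO_{<m}.
\]
We apply this for $m=n'-1,\dots,n$, and then average over the leads using (C). The result is
\[
\psi(\tau^{t+n'-n}A)=\psi_n(\tau_0^tA''),\qquad A''\in\cA^N(I),\quad I\subset(-\infty,n).
\]
Here $A''$ is independent of $t$ and $\psi$, and the map $A\mapsto A''$ is normal.

Let $j=\lfloor t/2\rfloor$. The observable $\tau^t_0A''$ is localized in $(-\infty,n-2j)$, so Proposition \ref{rec} can be applied $2j$ times. By the lattice invariance of $\psi$,
\[
\psi_n(\tau_0^tA'')=(\cP^j\psi_{n-2j})(\tau_0^tA'')=(\cP^j\psi_n)(\tau_0^{t-2j}A'').
\]
The last observable is localized in a fixed bounded interval. By Proposition \ref{conv} and homogeneity, the expression converges to $\eta_{N,n}(A'')$. This defines $\eta_N(A)$, and a limit state is stationary.

Finally, for $A\in\cA^N(I)$ with $I\subset(-\infty,n)$ we have $\psi(\tau^t\Xi_nA)=\psi_n(\tau_0^tA)$. Hence $(\eta_N)_n$ is the state $\eta_{N,n}$ of Proposition \ref{conv}. \qed

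{\it Proof of Proposition \ref{conv}.} We first take vacuum reservoirs and call the corresponding map $\cP_{\rm vac}$. Its dual satisfies
\[
\cP_{\rm vac}^*(A)\Omega=MA\Omega,\qquad M=\hat\cE\,\Gamma(Q_{n-1})\,\hat\cE\,\Gamma(Q_n).
\]
Here $\hat\cE$ is the compression of the unitary $R^{\otimes N}$ to $\cH_0^{\otimes N}$, $Q_n$ is the transposed $N\times N$ block of the rotation at $x=n$, and $\Gamma$ denotes second quantization. The contraction $M$ fixes $\Omega$ and preserves the finite-dimensional eigenspaces of $L_0$.

Suppose that $M$ has an eigenvector orthogonal to $\Omega$ with eigenvalue of modulus one. Then none of the four factors reduces its norm. A vector whose norm is preserved by $\hat\cE$ is invariant, in each tensor factor, under the rotations about two perpendicular axes. It is therefore $SO(3)^N$-invariant and fixed by $\hat\cE$. Hence our vector is an eigenvector of $\Gamma(Q_{n-1}Q_n)$, and $Q_{n-1}Q_n$ has an eigenvector with eigenvalue of modulus one. For this eigenvector nothing is lost to the leads, so its amplitude on wire 1 vanishes at both steps. Since $p\ne0$, the splitter between wires 1 and 2 forces the same on wire 2, and so on. The eigenvector is then zero, a contradiction.

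It follows that $M^{*j}\to|\Omega\rangle\langle\Omega|$ strongly. The functionals $A\mapsto\langle v,A\Omega\rangle$ are dense in the predual of $\cA^N(I)$, because $\Omega$ is separating. We conclude that $\|\cP^j_{\rm vac}\alpha\|\to0$ for every normal functional $\alpha$ with $\alpha(\mathbf 1)=0$.

For general reservoirs, Remark 2 gives $\cP^j=\EE\,\cP^j_\zeta$, where the finitely many leads involved are in coherent states with displacements $\zeta$. The function $\zeta\mapsto\|\cP^j_\zeta\alpha\|$ is continuous for locally uniform convergence and is at most $\|\alpha\|$. If $\alpha\neq0$ and $j$ is large, it is smaller than $\|\alpha\|$ at $\zeta=0$. Zero lies in the support of a centred Gaussian measure. Hence
\begin{equation}\label{strict}
\alpha\ne0,\quad\alpha(\mathbf 1)=0\quad\Longrightarrow\quad\|\cP^j\alpha\|<\|\alpha\|\ \text{ for some }j .
\end{equation}

Now let $\rho,\rho'$ be smooth. By \eqref{energy} and Lemma \ref{bounds}(a), their orbits are relatively compact. The norms $\|\cP^j(\rho-\rho')\|$ decrease to a limit. A limit point $\alpha$ of $\cP^j(\rho-\rho')$ therefore satisfies $\|\cP^j\alpha\|=\|\alpha\|$ for all $j$, and $\alpha=0$ by \eqref{strict}. Thus $\cP^j(\rho-\rho')\to0$, and by density this holds for all normal states. Taking $\rho'=\cP\rho$ shows that every limit point of the orbit of a smooth state is fixed. \qed

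\section{Moments of the NESS and proof of Theorem \ref{T2}}\label{s6}

Set $N_*=N+1+\nu$ and
\begin{equation}
z_n(y)=\begin{cases}y,&y\equiv n,\\y+\nu,&y\not\equiv n,\end{cases}
\qquad\qquad
\ve_n(y)=\ve_L+(\ve_R-\ve_L)\frac{z_{n+1}(y)}{N_*}.
\end{equation}
The function $z_n$ is increasing. It takes the values $0$ and $N_*$ on the left and right leads with contact point $n$. Since $p(1+\nu)=\nu$,
\begin{equation}\label{mart}
(1-p)z_n(y)+p\,z_n(y^*)=z_{n+1}(y).
\end{equation}

\begin{proposition}\label{mom}
We have $\mu_{n,y}(\R)=\ve_n(y)$ and $\eta_{N,n}(J_y(f)^4)\le C_f$. Moreover,
\begin{equation}\label{second}
\int k^2\mu_{n,y}(dk)\le\tfrac65\big(\ve_n(y)^2+\gamma_{n,y}\big),\qquad\gamma_{n,y}\ge0,\qquad\sum_{y=1}^N\gamma_{n,y}\le C .
\end{equation}
The constants do not depend on $N$.
\end{proposition}

Theorem \ref{T2} follows at once, since $z_{n+1}(y+1)-z_n(y+1)=-\nu$ for $y\equiv n$. Note that a Planck spectrum of mass $\ve$ has second moment $\frac65\ve^2$.

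We use the following observation here and in Section \ref{s8}. Let homogeneous states converge in norm on all local algebras. Suppose that the masses and second moments of their spectra are bounded, and that the expectations of $J(f)^4$ are bounded for each $f$. Then $J(f)^2$ is uniformly integrable, so the two-point functions converge. Hence the spectra converge weakly, their masses converge, and the upper bounds pass to the limit.

\medskip
{\it Proof.} Let $\rho_0$ be the vacuum and $\rho_n=\cP_n\rho_{n-1}$. These states are smooth and homogeneous, and they converge to the $\eta_{N,n}$ along each parity class. Equation \eqref{energy} describes a random walk absorbed at the leads. By \eqref{mart}, $\ve_n(y)$ solves it, and so $\rho_n(\Theta_y)-\ve_n(y)\to0$.

Next, consider the set $X$ of symbols $\sm_{yy'}=\sm_{y'y}$ ($y\neq y'$), $\sq_y$, $\sd_y$, with indices in $\{1,\dots,N\}$. Put
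\[
g_n(\sm_{yy'})=\rho_n(\Theta_y\Theta_{y'}),\qquad g_n(\sq_y)=\tfrac13\rho_n(\wick{J_y^4}),\qquad g_n(\sd_y)=\tfrac56\rho_n(\wick{J_y'^2}),
\]
with all fields at the same point. We think of a symbol as a pair of positions $(y,y')$, with $y'=y$ for $\sq_y$ and $\sd_y$. By Lemma \ref{wick}, the junctions act on $g$ by the matrix $\mathsf K$ which fixes every $\sm_{yy'}$ and has the rows
\[
\sq_y\to\tfrac13\sq_y+\tfrac23\sd_y,\qquad\sd_y\to\tfrac56\sq_y+\tfrac16\sd_y .
\]
In the rotation \eqref{split} of such a monomial, each term that is odd in some wire contains a wire exactly once, and so drops out. With $\sigma=p(1-p)$, the splitters therefore act by the matrix $\mathsf S_n$ with rows
\begin{align*}
\sq_y&\to(1-p)^2\sq_y+p^2\sq_{y^*}+2\sigma\,\sm_{yy^*},&\sd_y&\to(1-p)\sd_y+p\,\sd_{y^*},\\
\sm_{yy^*}&\to3\sigma(\sq_y+\sq_{y^*})+(1-6\sigma)\,\sm_{yy^*}.
\end{align*}
For $\sm_{yy'}$ with $y'\ne y^*$, the two positions jump to their partners independently, each with probability $p$. Symbols involving the left lead have the prescribed values
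\[
g(\sm_{0y})=\ve_L\,\rho(\Theta_y),\quad g(\sm_{0,N+1})=\ve_L\ve_R,\quad g(\sq_0)=\ve_L^2,\quad g(\sd_0)=\tfrac56\textstyle\int k^2d\mu_L,
\]
and similarly for the right lead.

By (A) we have $6\sigma<1$, so $\mathsf K$ and $\mathsf S_n$ are stochastic matrices. Both are reversible with respect to the weights
\[
\varpi(\sm)=1,\qquad\varpi(\sq)=\tfrac32,\qquad\varpi(\sd)=\tfrac65 .
\]
The associated chain leaves $X$ with positive probability from every starting point. Hence $g_n$ is bounded uniformly in $n$ and $N$, and converges to a sequence of period two, which we again call $g_n$. By Lemma \ref{bounds}(b) and the observation above, it only remains to bound $\sum_y|g_n(\sd_y)-\ve_n(y)^2|$.

Let $\delta_n=g_n-\ve_n(y)\ve_n(y')$ on $X$. The product $\ve_n(y)\ve_n(y')$ is fixed by $\mathsf K$. By \eqref{mart}, it is propagated exactly by $\mathsf S_{n+1}$, except in the rows $\sd_y$ and $\sm_{yy^*}$. There the errors are $\sigma a^2$ and $2\sigma a^2$, where $a=\ve_n(y)-\ve_n(y^*)=O(1/N)$. The product also takes the prescribed boundary values, except at $\sd_0$ and $\sd_{N+1}$. With $\mathsf S_{n+1}$ restricted to $X$, we thus have
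\begin{equation}\label{delta}
\delta_{n+1}=\mathsf S_{n+1}\mathsf K\,\delta_n+r_n .
\end{equation}
Here $r_n=O(1)$ at $\sd_1$ and $\sd_N$, $r_n=O(N^{-2})$ at $O(N)$ further symbols, and $r_n=0$ elsewhere.

We test \eqref{delta} against a Green function. With $z=z_n(y)$ and $z'=z_n(y')$, let
\[
G_n=\frac{\min(z,z')\,\big(N_*-\max(z,z')\big)}{N_*}+\tfrac12\mathbf 1_{y\ne y'}
=\frac{z+z'}2-\frac{zz'}{N_*}-\frac{|z-z'|-\mathbf 1_{y\neq y'}}2 .
\]
Then $G_n\ge0$, $G_{n+2}=G_n$ and $\mathsf KG_n=G_n$. We claim that on $X$,
\begin{equation}\label{super}
\mathsf S_nG_n\le G_{n+1}-\sigma\nu\,\mathbf 1_\sq ,
\end{equation}
where $\mathbf 1_\sq$ is the indicator function of the symbols $\sq_y$. As $G_n\ge0$, it suffices to check this for the unrestricted matrix.

If $y'\neq y,y^*$, the positions jump independently and keep their order, so \eqref{mart} gives equality. In the remaining rows, $\mathsf S_n$ propagates $z+z'$ exactly, and $\mathsf S_n(zz')\ge z_{n+1}(y)z_{n+1}(y')$ by the computation of the errors above. The image of $|z-z'|-\mathbf 1_{y\ne y'}$ under $\mathsf S_n$ is $0$ at $\sd_y$, $2\sigma\nu$ at $\sq_y$, and $(1-6\sigma)\nu$ at $\sm_{yy^*}$. The corresponding function at time $n+1$ has the values $0$, $0$ and $-\nu$. This proves \eqref{super}.

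Let $\langle\cdot,\cdot\rangle$ be the scalar product of $\ell^2(X,\varpi)$. Since $G_n=O(N)$, and $G_n=O(1)$ at $\sd_1$ and $\sd_N$, we have $\langle G_{n+1},|r_n|\rangle\le C$. By \eqref{delta}, \eqref{super} and reversibility,
\[
\langle G_{n+1},|\delta_{n+1}|\rangle\le\langle G_n,|\delta_n|\rangle-\sigma\nu\,\langle\mathbf 1_\sq,\mathsf K|\delta_n|\rangle+C .
\]
Finally, $\langle\mathbf 1_\sq,\mathsf K|\delta_n|\rangle\ge\sum_y|\delta_n(\sd_y)|$. Summing over one period gives \eqref{second} with $\gamma_{n,y}=|\delta_n(\sd_y)|$. \qed

\section{Entropy production}\label{s7}

Let $\rho$ be a normal state on $\cA^N(I)$, and let $\varphi=\rho\circ(E\circ R)^{\otimes N}$, a state on $\cF(I)^{\otimes N}$. For a set $B$ of wires, let $\varphi_B$ be the restriction of $\varphi$ to these wires, and let $E_B$ be $E$ applied on each of them. The number
\[
\Delta_I(\rho,B)=\|\varphi_B-\varphi_B\circ E_B\|
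\]
measures how far the rotated state is from being gauge invariant on $B$.

\begin{proposition}\label{ent}
There is a constant $C_I$, independent of $N$, such that for all disjoint sets of wires $B_1,\dots,B_r$,
\[
\sum_{i=1}^r\Delta_I(\eta_{N,n},B_i)^2\le C_I .
\]
\end{proposition}

{\it Proof.} We use Araki's relative entropy $S(\cdot|\cdot)\ge0$ and its standard properties \cite{OP}: monotonicity, convexity, additivity for products, and $S(\varphi|\varphi')\ge\frac12\|\varphi-\varphi'\|^2$. We also use that if $E'$ is a normal conditional expectation and $\varphi'=\varphi'\circ E'$, then
\begin{equation}\label{petz}
S(\varphi|\varphi')=S(\varphi|\varphi\circ E')+S(\varphi\circ E'|\varphi'),
\end{equation}
where the last term may be computed on the range of $E'$ (\cite{OP}, Theorem 5.15).

The vacuum is invariant under $E$ and $R$. Writing $E$ and $\cE$ also for their tensor powers, we get
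\[
S(\rho|\omega_0)=S(\varphi|\omega_0)=S(\varphi|\varphi\circ E)+S(\rho\circ\cE|\omega_0).
\]
Apply \eqref{petz} successively with $E_{B_1},E_{B_2},\dots$, and restrict the $i$-th term to the wires in $B_i$. This gives
\[
S(\varphi|\varphi\circ E)\ge\sum_iS(\varphi_{B_i}|\varphi_{B_i}\circ E_{B_i})\ge\tfrac12\sum_i\Delta_I(\rho,B_i)^2 .
\]

On a half-line $(x_0,\infty)$, the relative entropy between the vacuum and a coherent state with smooth, compactly supported displacement $\zeta$ is a constant times $\int_{x_0}^\infty(x-x_0)\zeta(x)^2dx$ \cite{Lo}. The order of the two states is immaterial, as one sees by applying the opposite displacement. We cut off $\zeta$ outside a neighbourhood of $I$ and use monotonicity, convexity and Remark 2. This shows that $S(\omega_L|\omega_0)$ and $S(\omega_R|\omega_0)$ are finite on $\cA(I)$. Let $s_I$ be their sum.

The splitters preserve the vacuum, and restriction does not increase relative entropy. For the states $\rho_n$ of Section \ref{s6} we therefore have
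\[
S(\rho_{n+1}|\omega_0)\le S(\rho_n|\omega_0)-\tfrac12\sum_i\Delta_I(\rho_n,B_i)^2+s_I .
\]
The entropies are nonnegative and vanish for $n=0$. Averaging over $n$ and using Proposition \ref{conv}, we obtain the claim with $C_I=4s_I$. \qed

\section{Proof of Theorem \ref{T3}}\label{s8}

The main ingredient is the following characterization of the thermal state.

\begin{proposition}\label{rigid}
Let $\rho$ be a locally normal homogeneous state of currents indexed by $\Z$. Assume that
\begin{itemize}
\item[(i)] $\rho$ is invariant under $O(\ell)$ acting on any $\ell$ wires, and under $\cE$ acting on any single wire;
\item[(ii)] for every $I$, the pull-back of $\rho$ to $\ell$ wires by the map $\iota$ of Lemma \ref{bounds} is a density matrix $\varrho^{(\ell)}$ with $\Tr\varrho^{(\ell)}L_0<\infty$;
\item[(iii)] the spectrum $\mu$ of one wire has mass $\ve=\pi^2T^2/3$, and $\int k^2d\mu\le\frac65\ve^2$.
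\end{itemize}
Then $\rho$ is the product of the thermal states $\omega_T$.
\end{proposition}

{\it Proof of Theorem \ref{T3}.} Suppose that \eqref{lte} fails. Then there is $c_0>0$ such that, along a sequence of values of $N$, at least $c_0N$ terms of the sum exceed $c_0$. By Proposition \ref{ent}, for each fixed $m$ and both parities of $n'$,
\[
\sum_y\Delta_{(-m,m)}\big(\eta_{N,n'},[y-m,y+m]\big)^2\le C_m .
\]
By this bound, \eqref{second} and a diagonal argument, we can choose positions $y_N$ with the following properties along a subsequence:
\begin{itemize}
\item the term of \eqref{lte} with $y=y_N$ exceeds $c_0$;
\item $y_N$ has fixed parity, $y_N/N\to\xi\in(0,1)$, and $\gamma_{n,y_N}\to0$;
\item $\Delta_{(-m,m)}(\eta_{N,n'},[y_N-m,y_N+m])\to0$ for all $m$ and $n'$.
\end{itemize}
By Lemma \ref{bounds}(a), we may also assume that the states $\eta_{N,n'}$, recentred at $y_N$, converge in norm on all local algebras to homogeneous states $\bar\rho_{n'}$. These satisfy (ii). By Proposition \ref{mom} and the observation following it, $\bar\rho_n$ satisfies (iii) on the central wire, with $T=T(\xi)$.

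We verify (i). The extension $\bar\rho_{n'}\circ E$ is invariant, on each wire separately, under the rotations about the $J$-axis. Since all $\Delta$'s vanish in the limit, the same is true of $\bar\rho_{n'}\circ E\circ R$. Hence $\bar\rho_{n'}\circ E$ is invariant under the rotations about two perpendicular axes, and so under $SO(3)$, on each wire separately. It follows that $\bar\rho_{n'}$ is invariant under $\cE$ and under $J_y\mapsto-J_y$, for each $y$.

In particular, $\bar\rho_{n\pm1}$ and $\bar\rho_n$ are related by the splitters alone. Therefore $\bar\rho_n$ is also invariant under the sign changes conjugated by the splitters at $x=n$ and at $x=n+1$. These splitters cover all pairs $(y,y+1)$. The product of a sign change and its conjugate is a rotation in the plane of such a pair, by the angle $\theta$ with $\cos\theta=1-2p$. By (A), $0<\theta<\pi/3$.

For three consecutive wires we thus obtain rotations by $\theta$ about two perpendicular axes. A proper closed subgroup of $SO(3)$ is contained in a conjugate of $O(2)$ or in the symmetry group of a regular polyhedron, and none of these contains both rotations. The symmetry group of a normal state is closed, so it contains $SO(3)$. Together with the sign changes, these groups generate $O(\ell)$ on any $\ell$ consecutive wires. This proves (i).

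By Proposition \ref{rigid}, $\eta^{(y_N)}_{N,n}\to\omega_{T(\xi)}^{\otimes\ell}$ in norm. Also $\omega_{T(y_N/N)}\to\omega_{T(\xi)}$ in norm on $\cA(I)$, by compactness and convergence on Weyl operators. This contradicts the choice of $y_N$. \qed

The proof of Proposition \ref{rigid} uses the next lemma, which is proved in Appendix \ref{appC}.

\begin{lemma}\label{gauss}
Let $\varsigma$ be a centred Gaussian density matrix on $\cH_0$ with $\Lambda=\Tr\varsigma L_0<\infty$, and let $w(u,v)=\varsigma(\wick{J(u)J(v)})$, a distribution. There is a continuous symmetric function $\Phi$, depending measurably on $\varsigma$, such that
\[
\Phi(u,u)=0,\qquad|\Phi|\le C(1+\Lambda),\qquad\partial_u\partial_v\Phi=-2w,
\]
and $\varsigma(J^s(u)J^s(v))=-(u-v)^{-2}\e^{-\Phi(u,v)}$ for $u\ne v$.
\end{lemma}

{\it Proof of Proposition \ref{rigid}.} Fix $I$. The density matrices $\varrho^{(\ell)}$ are consistent and permutation invariant. By the quantum de Finetti theorem \cite{HM}, $\varrho^{(\ell)}=\EE\,\varsigma^{\otimes\ell}$ for a random density matrix $\varsigma$ on $\cH_0$, and $\EE\Tr\varsigma L_0<\infty$.

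Let $Y$ be the difference between a bounded operator on two wires and its image under an element of $O(2)$. By (i),
\[
\EE|\varsigma^{\otimes2}(Y)|^2=\varrho^{(4)}(Y\otimes Y^*)=0 .
\]
The same argument applies to $Y=\cE(A)-A$ with $A\in\cA(I)$. Using countable dense sets, we find that almost surely $\varsigma\otimes\varsigma$ is $O(2)$-invariant and $\varsigma\circ\cE=\varsigma$ on $\cA(I)$.

The first property implies that $\varsigma(W(f))$ is even in $f$ and equals $\varsigma(W(f/\sqrt2))^2$. Since the variances are finite, iteration shows that $\varsigma$ is a centred Gaussian state. By the second property, $J$ and $J^s$ have the same two-point function on $I$. With $r=|u-v|$, Lemma \ref{gauss} then gives Liouville's equation
\begin{equation}\label{liou}
w=-\tfrac12\partial_u\partial_v\Phi=\frac{1-\e^{-\Phi}}{r^2},\qquad u,v\in I,\quad u\ne v .
\end{equation}
The thermal state corresponds to the solution
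\[
\Phi_T=2\log\frac{\sinh\pi Tr}{\pi Tr}\ge0,\qquad
w_T=\frac1{r^2}-\frac{\pi^2T^2}{\sinh^2\pi Tr}=\ve-\tfrac35\ve^2r^2+O(r^4).
\]
We have to show that $\delta=\Phi-\Phi_T$ vanishes almost surely. All estimates below are uniform in $u,v\in I$.

\emph{Step 1: $\delta$ is small near the diagonal.} The average of $w$ is $\bar w(r)=\int\e^{ikr}d\mu$. By (iii), $\bar w-w_T=cr^2+o(r^2)$ with $c\ge0$. A continuous symmetric function that vanishes on the diagonal is determined by its mixed derivative. Hence
\[
\EE\,\delta=2\int_0^r(r-s)(\bar w-w_T)(s)\,ds=\tfrac c6r^4+o(r^4).
\]
Averaging \eqref{liou} gives $\EE\,\e^{-\Phi}=1-r^2\bar w$ almost everywhere. By Fatou's lemma, $\EE\,\e^{-\Phi}\le1-r^2\bar w$ everywhere. Therefore $\EE\,\e^{-\delta}\le1-cr^4+o(r^4)$. The function $\chi(\delta)=\e^{-\delta}-1+\delta$ is nonnegative, and we get
\[
0\le\EE\,\chi(\delta)\le-\tfrac56cr^4+o(r^4).
\]
Thus $c=0$. Since $\chi(\delta)\ge\frac13\min(\delta^2,|\delta|)$, we conclude that
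\begin{equation}\label{small}
\EE\,\delta=o(r^4),\qquad\EE\,\chi(\delta)=o(r^4),\qquad\EE|\delta|=o(r^2).
\end{equation}

\emph{Step 2: an integral equation.} For $u<v$ we claim that, almost surely,
\begin{equation}\label{volt}
\delta(u,v)=\iint_{[u,v]^2}\frac{\e^{-\Phi_T}\,(1-\e^{-\delta})}{(u'-v')^2}\,du'dv' .
\end{equation}
The integrand is $w-w_T$. The expectation of its modulus is bounded, by \eqref{small} and $|1-\e^{-\delta}|\le|\delta|+\chi(\delta)$. Partition $[u,v]$ by points $u_j$, and integrate \eqref{liou} over the off-diagonal rectangles. This shows that $\delta(u,v)-\sum_j\delta(u_j,u_{j+1})$ equals the integral over the complement of the diagonal squares. As the mesh tends to zero, the sum tends to zero in mean by \eqref{small}. This proves \eqref{volt}.

\emph{Step 3: $\delta\le0$.} Let $q(r)$ be the supremum of $\EE\,\delta_+(u,v)/(u-v)^2$ over $0<|u-v|\le r$. It is finite, and $q(r)\to0$ as $r\to0$. We have $\e^{-\Phi_T}(1-\e^{-\delta})\le\delta_+$. Three quarters of the square $[u,v]^2$ consist of points with $|u'-v'|\le|u-v|/2$. Hence \eqref{volt} gives
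\[
q(r)\le\tfrac34q(r/2)+\tfrac14q(r).
\]
Thus $q(r)\le q(r/2)\le\dots$, and $q=0$. So $\delta\le0$ almost surely, and \eqref{small} improves to $\EE|\delta|=O(r^4)$.

\emph{Step 4: $\delta=0$.} For a subinterval $I'\subset I$, let $\mathcal Z$ be the event that $|\delta|\le1$ on $I'\times I'$. Let $m<\infty$ be the supremum of $r^{-4}\,\EE(\mathbf 1_{\mathcal Z}|\delta|)$ over $I'\times I'$. On $\mathcal Z$ we have $|1-\e^{-\delta}|\le2|\delta|$, and $\iint_{[u,v]^2}(u'-v')^2=r^4/6$. So \eqref{volt} gives $m\le m/3$, that is, $m=0$.

Now let $u_0$ be the left endpoint of $I$, and consider the continuous function $x\mapsto\sup_{[u_0,x]^2}|\delta|$. It vanishes at $u_0$. By what we just proved, almost surely it takes no value in $(0,1]$ at rational points. Hence it vanishes identically.

Thus almost surely $w=w_T$ on $I\times I$, and $\varsigma=\omega_T$ on $\cA(I)$. Since $I$ was arbitrary, the proposition follows. \qed

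\appendix

\section{Construction of the dynamics}\label{appA}

{\it Proof of Proposition \ref{dyn}.} For vector-valued test functions write $W(f)W(g)=\e^{i\mathfrak s(f,g)}W(g)W(f)$. The form $\mathfrak s$ is a multiple of $\int(f'\cdot g-f\cdot g')$. It is defined and translation invariant on all smooth functions with compactly supported derivative. We have $F_eW(f)F_e^*=\e^{i\mathfrak s(B_e,f)}W(f)$, where $B_e$ is a multiple of $v_e$ times the primitive of $b(\cdot-n)$.

Let $f^t=f(\cdot+t)$. We set $\tau_0^t(W(f))=W(f^t)$, and we let $\tau_0^t(F_e)$ be the translate of $F_e$ in $\cF_e$. By (F2), this is a phase times $F_eW(B_e^t-B_e)$. For two links, these unitaries commute up to the factor
\[
\exp i\big[\mathfrak s(B_e^t,B_{e'}^t)-\mathfrak s(B_e,B_{e'})\big]=1,
\]
and they implement the translated automorphisms. Actions which differ by a unitary cocycle have canonically isomorphic crossed products (\cite{Ta}, Section X.1). Hence $\tau_0^t$ extends normally to the local algebras, and it defines a group of automorphisms of $\cO$.

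For $e=(n,y)$ let
\[
U_e^t=\exp\big(iJ_e^c(\lambda_e^t)\big),\qquad\lambda_e^t(x)=\int_0^t\lambda(x-n+s)\,ds .
\]
Since $J^c_e$ has scalar commutators with itself, $U_e^t$ is, up to a phase, the interaction-picture propagator of the junction $e$, and $U_e^{s+t}$ is proportional to $U^s_e\,\tau_0^s(U_e^t)$. For $|t|\le\frac14$ it is localized in the link $e$. So for such $t$ the $U_e^t$ commute with each other, and all but finitely many commute with a given local algebra. We define
\begin{equation}\label{def}
\tau_S^t=\Ad\Big(\prod_{e\text{ in the layers }S}U_e^t\Big)\circ\tau_0^t,\qquad|t|\le\tfrac14 .
\end{equation}
The group law holds for $|s|,|t|\le\frac18$, so \eqref{def} extends uniquely to a group. Formally, its generator is the commutator with \eqref{ham}. The statement about gauge transformations is clear from \eqref{def}.

(a) Let $0\le t\le\frac14$ and $n+\frac12\le x\le n+1$. Then $\tau_0^t$ maps $\cO_{<x}$ into $\cO_{<x-t}$, and by (F3) conjugation with the $U_e^t$ preserves $\cO_{<x-t}$. If $x=n+\frac12$, this algebra commutes with the $U_e^t$ of the layers $\ge n$, which are localized in $(x-t,\infty)$. Iteration gives (a).

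(b) By iteration of \eqref{def}, $\tau^t_S\tau_0^{-t}$ is a product of conjugations by unitaries $\tau_0^r(U_e^s)$ with $r\ge0$, $0\le s\le\frac14$ and $e$ in the layers $S$. These unitaries lie in $\cO_{<n}$, and only finitely many of them act on a given local algebra.

(c) If $B$ is localized in $(n,\infty)$, then so is $\tau_0^{-s}B$ for $s\ge0$. It commutes with the factors in \eqref{def} for $S=(-\infty,n)$, and hence $\tau^s_{<n}\tau_0^{-s}B=B$. For any $A\in\cO^{\ge n}$, the observable $\tau_0^{-s}A$ is localized in $(n,\infty)$ once $s$ is large. So the limit is attained, and it satisfies $\tau^t_{<n}\Xi_n=\Xi_n\tau_0^t$. For $|t|\le\frac14$, $\Xi_n$ fixes the $U_e^t$ of the layers in $[n,n')$. The general intertwining relation now follows from \eqref{def}.

(d) The nets $\cF_e$ of one layer commute with each other, so \eqref{def} holds for all $t$ when $S=\{n\}$. By (c), for large $s$,
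\[
\Xi_{n+1}(A)=\tau^s_{<n+1}\Xi_n\tau_0^{-s}(A)=\Xi_n\tau^s_{\{n\}}\tau_0^{-s}(A)=\Xi_n\Big(\Ad\prod_eU_e^s\,(A)\Big),
\]
where the product runs over layer $n$. On the support of $A$ we have $\lambda_e^s=\int\lambda$, and (F3) completes the proof. \qed

\section{Energy bounds}\label{appB}

{\it Proof of Lemma \ref{bounds}.} All operator inequalities below are meant as inequalities between expectations in smooth states. For real $h\in C_c^\infty(\R)$ put $a(k)=J(h\e^{-ik\,\cdot})$. As in the theory of quantum energy inequalities \cite{FE}, we have
\[
\frac1\pi\int_0^\infty a(k)^*a(k)\,dk=\Theta(h^2)+c_h .
\]
Indeed, the Wick-ordered part of the integrand is even in $k$, and the vacuum part decays rapidly. Put $D=\Theta(h^2)+c_h+1$.

Let $f$ be a complex test function supported where $h=1$, and let $\tilde f(k)=\int f\e^{iku}du$. Then
\[
J(f)=A_f+A_{\bar f}^*,\qquad A_f=\frac1{2\pi}\int_0^\infty\tilde f(k)a(k)\,dk .
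\]
Let $(f_j)$ be a family of such functions which satisfies a Bessel inequality in $L^2(\R)$. Then $\sum_jA_{f_j}^*A_{f_j}\le CD$, and the same holds for the family $(\bar f_j)$. The commutator $[A_{\bar f},A_{\bar f}^*]$ is a number, bounded by $C\int_0^\infty(1+k)|\tilde f(-k)|^2dk$, because multiplication by $h$ is bounded on $H^{1/2}$. Therefore
\begin{equation}\label{bessel}
\sum_jJ(f_j)^*J(f_j)\le CD+C\sum_j\int_0^\infty(1+k)\,|\tilde f_j(-k)|^2dk .
\end{equation}

(a) Choose an increasing diffeomorphism $\theta:\R\to\R$ which equals $2\arctan u$ on $I$. Choose a real $\chi\in C_c^\infty(\R)$, equal to $1$ on $I$, such that the sum of $\chi(u)^2$ over all $u$ with $\theta(u)\equiv\vartheta$ (mod $2\pi$) is $1$ for every $\vartheta$. For $f\in C^\infty(S^1)$, let $[f]$ be its average against a fixed smooth probability density supported outside the image of $I$. Define
\[
\iota f=\chi\cdot(f-[f])\circ\theta .
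\]
This map is the identity on $C_c^\infty(I)$. It preserves $\int(f'g-fg')$, since the terms containing $\chi'$ cancel.

Take $h=1$ on the support of $\chi$, and let $f_j=\iota(\e^{-ij\vartheta})$, $j\ge1$. These functions satisfy a Bessel inequality. The last sum in \eqref{bessel} is finite, because $[\e^{-ij\vartheta}]$ decays rapidly in $j$ and the phase $j\theta(u)+ku$ has no stationary point. Hence in the pulled-back state the expectation of $L_0=\sum_j a_j^*a_j$ is at most $C\rho(D)$, on each wire. A regular state with finite mean particle number is given by a density matrix on Fock space (\cite{BR}, Theorem 5.2.14). This proves (a).

(b) Take $h=1$ on the support of $f$ and write $J=J(f)$. By \eqref{bessel}, $J^2\le CD$, and so $\rho(J^4)\le C\rho(JDJ)$. Now
\[
2JDJ=J^2D+DJ^2-[J,[J,D]],
\]
and the double commutator is a number. The Schwarz inequality gives $\rho(J^4)\le C(1+\rho(D^2))$.

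By \eqref{TT}, with $r=u-v$,
\[
\rho(\Theta(u)\Theta(v))=2(r+i0)^{-4}-4\rho(\Theta)(r+i0)^{-2}+Y(r),
\]
where $Y$ is smooth and even, and $Y(0)=\rho(\wick{J^4}+2\wick{J'^2})$. The left side is positive definite. The Fourier transforms of the two singular terms are functions supported in $k>0$. So the Fourier transform of $Y$ is a positive measure on $k\le0$, and by evenness everywhere. Hence $|Y|\le Y(0)$, and $\rho(D^2)\le C(1+\rho(\Theta)+Y(0))$. \qed

\section{Gaussian states of finite energy}\label{appC}

{\it Proof of Lemma \ref{gauss}.} We have $\int_u^vJ=\sum_{j\ge1}(c_ja_j+\bar c_ja_j^*)$, where the $c_j(u,v)$ are continuous and $|c_j|\le2/j$. Let $X_M^-=\sum_{j\le M}c_ja_j$, $X_M=X_M^-+X_M^{-*}$, and $\Phi_M=\varsigma(\wick{X_M^2})$. Then
\[
\varsigma(X_M^{-*}X_M^-)\le C\Lambda,\qquad\varsigma(X_M^-X_M^{-*})\le C\big(\Lambda+\log(1+M)\big).
\]
By the Schwarz inequality,
\[
|\Phi_M-\Phi_{M-1}|\le\frac CM\,\varsigma(a_M^*a_M)^{1/2}\big(\Lambda+\log(1+M)\big)^{1/2}.
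\]
Since $\sum_M\varsigma(a_M^*a_M)=\Lambda$, the sum of the right sides is at most $C(1+\Lambda)$. Thus $\Phi_M$ converges uniformly to a continuous function $\Phi$. It is symmetric, vanishes on the diagonal, and satisfies $\partial_u\partial_v\Phi=-2w$.

Let $\varsigma_M$ be the restriction of $\varsigma$ to the first $M$ modes, tensored with the vacuum of the other modes. By \eqref{vertex} and the Gaussian formula,
\[
\varsigma_M(J^s(u)J^s(v))=-(u-v)^{-2}\,\varsigma(\wick{\cos\sqrt2X_M})=-(u-v)^{-2}\e^{-\Phi_M},\qquad u\ne v .
\]
We have $\varsigma_M\to\varsigma$ in trace norm, and $\Tr\varsigma_ML_0\to\Lambda$. By (F4), $C(1+L_0)\pm J^s(f)^2$ are closed positive forms for large $C$. Lower semicontinuity for both signs shows that $\varsigma_M(J^s(f)^2)\to\varsigma(J^s(f)^2)$. By polarization, we may pass to the limit in the last display. \qed

\end{document}
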